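\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Pythagorean pairs of shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:1}

Since the theorem of Green and Tao \cite{GT2008} on arithmetic progressions, a great deal has been learned about linear patterns in the set $\mathcal P$ of primes. For patterns invariant under dilation the natural sets to study are the shifted primes $\mathcal P-1$ and $\mathcal P+1$, and L\^e \cite{Le2012} showed that partition regular linear systems remain partition regular there.

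Much less is known about nonlinear patterns. Two positive integers form a \emph{Pythagorean pair} if their squares add up to a square. Frantzikinakis, Klurman and Moreira \cite{FKM2025}, building on work of Frantzikinakis and Host \cite{FH2017}, proved that every finite colouring of the positive integers contains a monochromatic Pythagorean pair. In the shifted primes, Richter and Ter\"av\"ainen \cite{RT2026} very recently found arbitrarily long geometric progressions.

Whether the shifted primes contain infinitely many Pythagorean pairs, such as $13-1$ and $17-1$, has to my knowledge remained open, even when no colouring is involved. A positive answer would follow from the case $3/4$ of a conjecture of Schinzel and Sierpi\'nski \cite{SS1958}.

\smallskip
\noindent
{\bf Conjecture SS}.
{\it Let $h=\pm1$. Every positive rational number equals $(p-h)/(q-h)$ for infinitely many pairs of primes $p,q$.}

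\smallskip
This is not known for any given number other than $1$. The Maynard--Tao method \cite{May2016} proves it for the quotient of some two members of any sufficiently large set of positive integers. To obtain a Pythagorean pair in this way one would need a large set in which every two members form such a pair. A set of three is an Euler brick, and I know of no set of four.

We answer the question here, together with its colouring version. In addition we make the hypotenuse a shifted almost prime.

\begin{theorem}
\label{th:1}
Let $h=\pm1$, and let the primes be coloured with $c$ colours. There is a constant $u=u(c)$ such that for all sufficiently large $x$ there are at least $x\exp(-\sqrt{\log x})$ pairs of primes $p,q\le x$ of the same colour for which
\begin{equation}
\label{eq:1.1}
(p-h)^2+(q-h)^2=v^2,
\end{equation}
where $v$ is a positive integer and $v+h$ has at most $u$ prime factors.
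\end{theorem}

The result is unconditional, and it contains the theorem of \cite{FKM2025} quoted above. There are only $O(x\log x)$ Pythagorean pairs up to $x$, so the exponent of $x$ is best possible. Our method does not make $v+h$ prime, and it does not cover the pairs consisting of a leg and the hypotenuse, which \cite{FKM2025} also treats in the integers.

\section{Preparation. Reduction of Theorems~\ref{th:1} and~\ref{th:2} to Lemma~\ref{lem:1}}
\label{sec:2}

Apart from the assertion about $v+h$, which is proved at the end of this section, Theorem~\ref{th:1} is a special case of

\begin{theorem}
\label{th:2}
Let $\rho\in\Q(t)$ be a rational function whose zeros and poles are all simple and lie in $\Q\cup\{\infty\}$. Suppose that $\rho(t_0)=1$ and $\rho'(t_0)\ne0$ for some real $t_0$. Let $h=\pm1$, and let the primes be coloured with $c$ colours. Let $x$ be sufficiently large and $M=(\log x)^{18}$. Then there are $\gg M^2$ pairs of integers $m,n=O(M)$ for each of which the equation
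\begin{equation}
\label{eq:2.1}
\frac{p-h}{q-h}=\rho\Bigl(\frac mn\Bigr)
\end{equation}
has at least $x\exp(-\sqrt{\log x})$ solutions in distinct primes $p,q\le x$ of the same colour. The implied constants depend only on $\rho$ and $c$.
\end{theorem}

\noindent
{\bf Remark}.
\begin{itemize}
\item[(i)] The function $\rho(t)=(t^2-1)/(2t)$ gives \eqref{eq:1.1}.

\item[(ii)] If $0<\theta<\pi$ and $\cos\theta\in\Q$, then $\rho(t)=(t^2-1)/(2t-2\cos\theta)$ satisfies the hypotheses, and $\rho^2-2\rho\cos\theta+1=(\rho-t)^2$. So we also get rational triangles in which two shifted primes enclose the angle $\theta$.

\item[(iii)] The colour classes cannot be replaced by an arbitrary set of primes of positive relative density. For $h=1$ there is no solution of \eqref{eq:1.1} with $p\equiv q\equiv3\pmod4$.
\end{itemize}

If $\rho$ has degree $k$, we can write
\begin{equation}
\label{eq:2.2}
\rho\Bigl(\frac mn\Bigr)=\kappa\,\frac{L_1(m,n)\cdots L_k(m,n)}{L_{k+1}(m,n)\cdots L_{2k}(m,n)},
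\qquad L_i(m,n)=a_im+b_in,
\end{equation}
with $\kappa\in\Q$ and pairwise non-proportional integral forms $L_i$. The theorem is unaffected by a rational linear change of $(m,n)$, and constant factors of the forms can be moved into $\kappa$. We may therefore assume that
\begin{equation}
\label{eq:2.3}
L_{2k}(m,n)=n,\qquad L_i(t_0,1)>0\quad(1\le i\le2k),\qquad\kappa>0.
\end{equation}
In particular $a_i\ne0$ for $i<2k$. In the case of Theorem~\ref{th:1} we take the forms $m+n$, $m-n$, $m$, $n$, with $\kappa=1/2$ and $t_0=1+\sqrt2$.

By a \emph{character} we mean a homomorphism from the multiplicative group $\Q_{>0}$ to the unit circle. All that we need to know about $\rho$ is contained in

\begin{lemma}
\label{lem:1}
For $0<\eta<1$ and $\varepsilon>0$ there is a constant $C_0$ such that for all large $M$ there is a probability measure $\mu$ on $\Z^2$ with the following properties.
\begin{itemize}
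\item[\rm(a)] We have $\mu(m,n)\le C_0M^{-2}$. On the support of $\mu$ we have $|m|,|n|\le C_0M$, and each $L_i(m,n)$ is positive and has no prime factor exceeding $M^\eta$.
\item[\rm(b)] Every character $\chi$ satisfies $\Re\sum_{m,n}\mu(m,n)\,\chi(\rho(m/n))\ge-\varepsilon$.
\end{itemize}
\end{lemma}

We prove this in Section~\ref{sec:3}. To apply it we follow Richter and Ter\"av\"ainen \cite{RT2026} in considering the numbers $Wdz+h$ for one large variable $z$ and many smooth multipliers $d$. As in the work of Pintz \cite{Pin2017}, the primes are counted as a positive proportion of the numbers with no prime factor below a fixed power of $x$. The uses of Cauchy's inequality are of the kind familiar from \cite{GT2008} and \cite{CFZ2015}. In place of a relative Szemer\'edi theorem we prove a relative form of Hoffman's eigenvalue bound for independent sets (Lemma~\ref{lem:4}).

The letter $\ell$ always denotes a prime, $P^-(n)$ is the least prime factor of $n$, and $\E$ denotes an average. Let $u$ be an integer which is sufficiently large in terms of $c$, and put
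\begin{gather}
\label{eq:2.4}
K=4cu,\qquad \xi=u^{-u/2},\\
\label{eq:2.5}
y=(\log x)^{1/12}=M^{1/216},\quad E=\lceil y^2\rceil,\quad w=y^4,\quad N=\lfloor xe^{-3w}\rfloor .
\end{gather}
We let $x\to\infty$ with $\rho$, $c$ and $u$ fixed. Implied constants in error terms containing $\xi$ are absolute. Other implied constants may depend on $\rho$, $c$ and $u$.

We use two classical results. The first is Page's theorem \cite[Chapter~20]{Dav2000}, and the second is the fundamental lemma of the sieve \cite[Theorem~2.5]{HR1974}.

\smallskip
\noindent
{\bf Proposition A}.
{\it There is an absolute $c_0>0$ such that
\[
\psi(X;D,a)=\frac X{\varphi(D)}+O\bigl(Xe^{-c_0\sqrt{\log x}}\bigr)
\]
for $\sqrt x\le X\le x$, $(a,D)=1$ and $D\le e^{\sqrt{\log x}}$, unless $D$ is a multiple of one exceptional modulus $D_1=D_1(x)$. If $D_1$ exists, it is the conductor of a real primitive Dirichlet character, and it tends to infinity with $x$.}

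\smallskip
\noindent
{\bf Proposition B}.
{\it Let $H$ be a product of at most $16$ linear polynomials over $\Z$. Suppose that $H$ has $\omega(\ell)\le\min(16,\ell/2)$ roots modulo each prime $\ell$. If $u$ exceeds an absolute constant, then the number of $z\in(N,2N]$ with $P^-(H(z))\ge N^{1/u}$ is
\[
N\prod_{\ell<N^{1/u}}\Bigl(1-\frac{\omega(\ell)}\ell\Bigr)\Bigl(1+O\bigl(\xi+e^{-\sqrt{\log N}}\bigr)\Bigr).
\]}

Let $B$ be the largest prime factor of $D_1$. Since $D_1$ is squarefree apart from a factor dividing $8$, we have $B\to\infty$. If there is no exceptional modulus, all references to $B$ are to be ignored. Put
\[
W=\prod_{\ell\le w,\ \ell\ne B}\ell,\qquad V=\prod_{\ell<N^{1/u},\ \ell\nmid W}\Bigl(1-\frac1\ell\Bigr).
\]
By Mertens' theorem,
\begin{equation}
\label{eq:2.6}
\frac W{\varphi(W)}\cdot\frac1V=(e^\gamma+o(1))\frac{\log N}u,\qquad\text{so that}\quad\frac1V\le\log x .
\end{equation}
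The variable $z$ runs uniformly over the integers of $(N,2N]$ and is usually suppressed. For a positive integer $d$ we define
\begin{equation}
\label{eq:2.7}
\nu(d)=\begin{cases}1/V&\text{if }P^-(Wdz+h)\ge N^{1/u},\\0&\text{otherwise.}\end{cases}
\end{equation}
Only $d\le\exp(2y^3)$ will occur. For these $Wd\le e^{2w}$ and $Wdz+h\le x$.

\begin{lemma}
\label{lem:2}
If $t\le16$ and $d_1,\dots,d_t\le\exp(2y^3)$ are distinct, then
\[
\E_z\,\nu(d_1)\cdots\nu(d_t)=1+O(\xi).
\]
If at least one factor $\nu(d_i)$ is replaced by $\nu(d_i)-1$, the average is $O(\xi)$.
\end{lemma}

\begin{proof}
Take $H(z)=\prod_i(Wd_iz+h)$. Then $\omega(\ell)=0$ for $\ell\mid W$. For $\ell\nmid W$ we have $\omega(\ell)\le t$, with equality unless $\ell$ divides $\Delta=\prod_id_i\prod_{i<j}|d_i-d_j|$. Since $\log\Delta\ll y^3$,
\[
\sum_{\ell\mid\Delta,\ \ell\nmid W}\frac1\ell\ll\frac1B+\frac{y^3}w=o(1).
\]
Also $\sum_{\ell\nmid W}\ell^{-2}=o(1)$. So the product in Proposition~B is $(1+o(1))V^t$, which gives the first assertion. The second follows on multiplying out, because the main terms cancel.
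\end{proof}

Take $\mu$ from Lemma~\ref{lem:1} with $\eta=1/216$ and $\varepsilon=1/(4K)$. By (a), the pairs with $B\mid\prod_iL_i(m,n)$ have measure $O(1/B+1/M)=o(1)$. We remove them and renormalize. Then (a) holds with $2C_0$, and (b) holds with $\varepsilon=1/(2K)$. A fixed non-constant rational function $R$ takes each value at boundedly many points, so (a) gives
\begin{equation}
\label{eq:2.8}
\sup_\alpha\ \mu\{(m,n):R(m/n)=\alpha\}\ll M^{-1}=(\log x)^{-18}.
\end{equation}
By \eqref{eq:2.6}, an event of probability $O(1/M)$ contributes $o(1)$ to the average of any product of at most $16$ factors $\nu$ or $\nu-1$. We call such events \emph{negligible}.

Let $\mathcal L$ be the set of primes $\ell\le y$ other than $B$, and let $G=(\Z/E\Z)^{\mathcal L}$. For $g\in G$ with coordinates $e_\ell\in\{0,\dots,E-1\}$ put
\[
d(g)=\prod_{\ell\in\mathcal L}\ell^{e_\ell},\qquad\nu(g)=\nu(d(g)).
\]
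On the support of $\mu$ the rational number $\rho(m/n)$ is composed of primes of $\mathcal L$, with exponents $O(\log M)$. Let $r=r(m,n)\in G$ be its vector of exponents modulo $E$. This vector determines $\rho(m/n)$, so by \eqref{eq:2.8} it takes each value with probability $O(1/M)$.

Let $I$ be the set of $g\in G$ all of whose coordinates lie in $[\sqrt y,E-\sqrt y]$. Then $|I|=(1-o(1))|G|$, and
\begin{equation}
\label{eq:2.9}
d(g+r(m,n))=d(g)\rho(m/n)\qquad(g\in I).
\end{equation}
The analogous identity holds if a bounded number of such vectors are added to or subtracted from $g\in I$.

The modulus $Wd(g)$ has the same prime factors as $W$, so it is not a multiple of $D_1$. By Proposition~A, the number $Wd(g)z+h$ is prime for a proportion $(1+o(1))W/(\varphi(W)\log N)$ of all $z$. For a colour class $\mathcal A$ put
\[
f(g)=\begin{cases}1/V&\text{if }Wd(g)z+h\in\mathcal A,\\0&\text{otherwise.}\end{cases}
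\]
Then $0\le f\le\nu$, and by \eqref{eq:2.6} we can choose $\mathcal A$ so that
\begin{equation}
\label{eq:2.10}
\frac1{cu}\le\delta:=\E_{g,z}f(g)\le1 .
\end{equation}

On the functions of $(g,z)$, with the inner product given by $\E_{g,z}$, consider the self-adjoint operator
\[
P\phi(g)=\frac12\sum_{m,n}\mu(m,n)\bigl(\phi(g+r(m,n))+\phi(g-r(m,n))\bigr).
\]
It is diagonalized by the Fourier transform on $G$, and each eigenvalue is one of the quantities in (b). Hence
\begin{equation}
\label{eq:2.11}
P1=1,\qquad\text{all eigenvalues of $P$ lie in }\Bigl[-\frac1{2K},\,1\Bigr].
\end{equation}
We want a positive lower bound for $\langle f,Pf\rangle$. It does not follow from \eqref{eq:2.11} alone, because $\langle f,f\rangle$ is unbounded. The next lemma makes up for this.

\begin{lemma}
\label{lem:3}
For all integers $a,b\ge1$ we have
\[
\E_{g,z}\,(\nu-1)\,(P^af)\,(P^bf)=O(\xi^{1/4}).
\]
\end{lemma}

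\begin{proof}
We first note a general inequality. Let $\sigma,\sigma',\tau,\tau'$ be independent random variables, independent also of $(g,z)$, where $\sigma'$ is distributed like $\sigma$ and $\tau'$ like $\tau$. Let $|\phi_1(\sigma)|\le A_1(\sigma)$ and $|\phi_2(\tau)|\le A_2(\tau)$. These functions and $H(\sigma,\tau)$ are real and may depend on $(g,z)$. Applying Cauchy's inequality first with the weight $A_1(\sigma)$ and then with the weight $A_2(\tau)A_2(\tau')$, we get
\begin{multline}
\label{eq:2.12}
\bigl|\E\,\phi_1(\sigma)\phi_2(\tau)H(\sigma,\tau)\bigr|^4
\le\bigl(\E A_1(\sigma)\bigr)^2\cdot\E A_2(\tau)A_2(\tau')\\
\times\E\,A_1(\sigma)A_1(\sigma')A_2(\tau)A_2(\tau')\,
H(\sigma,\tau)H(\sigma,\tau')H(\sigma',\tau)H(\sigma',\tau').
\end{multline}

Now let $\sigma$ and $\tau$ be sums of $a$ and of $b$ independent copies of $\pm r$, with random signs. Each takes any given value with probability $O(1/M)$. Replacing $g$ by $g+\sigma+\tau$, we see that the average in the lemma is
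\[
\E\,(\nu(g)-1)f(g-\sigma)f(g-\tau)=\E\,f(g+\sigma)f(g+\tau)\bigl(\nu(g+\sigma+\tau)-1\bigr).
\]
Apply \eqref{eq:2.12} with $A_1=\nu(g+\sigma)$, $A_2=\nu(g+\tau)$ and $H=\nu(g+\sigma+\tau)-1$. Eight points of $G$ occur on the right. The difference of any two of them contains one of $\sigma,\sigma',\tau,\tau'$ with coefficient $\pm1$, so they are distinct outside a negligible event. By Lemma~\ref{lem:2} the first two averages are at most $2$, and the last is $O(\xi)$.
\end{proof}

\begin{lemma}
\label{lem:4}
We have $\langle f,Pf\rangle\ge\delta^2/2$.
\end{lemma}

\begin{proof}
For a real polynomial $T$ with $T(0)=0$ put $\Lambda(T)=\langle f,T(P)f\rangle$, and let $\|T\|$ be the sum of the absolute values of its coefficients. Cauchy's inequality, the bound $f\le\nu$ and Lemma~\ref{lem:3} give
\begin{equation}
\label{eq:2.13}
\Lambda(T)^2\le\delta\,\E\,\nu\cdot(T(P)f)^2\le\delta\Lambda(T^2)+O\bigl(\|T\|^2\xi^{1/4}\bigr).
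\end{equation}
Choose $T(\lambda)=\lambda(1-\lambda)^K$. Then $\|T\|=2^K$ and $\|T^2\|=4^K$. On the interval in \eqref{eq:2.11} we have $|T|\le1/K$, so that $0\le\Lambda(T^4)\le K^{-2}\Lambda(T^2)$. Put
\[
\vartheta=2^K\xi^{1/16}=2^{4cu}u^{-u/32}.
\]
As $u\to\infty$ this tends to zero faster than any power of $1/u$. Using \eqref{eq:2.13} with $T^2$ in place of $T$, we find
\[
\Lambda(T^2)^2\le\delta K^{-2}\Lambda(T^2)+O(\vartheta^4),\quad\text{whence}\quad\Lambda(T^2)\le\delta K^{-2}+O(\vartheta^2).
\]
Another use of \eqref{eq:2.13} gives $|\Lambda(T)|\le\delta/K+O(\vartheta)$, with an absolute implied constant.

The polynomial $\lambda-T(\lambda)=\lambda\bigl(1-(1-\lambda)^K\bigr)$ is non-negative on $[-1,1]$ and equals $1$ at $\lambda=1$. The projection of $f$ to the constants is $\delta$, and therefore $\langle f,Pf\rangle-\Lambda(T)\ge\delta^2$. Thus
\[
\langle f,Pf\rangle\ge\delta^2-\frac\delta K-O(\vartheta).
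\]
By \eqref{eq:2.4} and \eqref{eq:2.10} we have $\delta/K\le\delta^2/4$, and the error term is also at most $\delta^2/4$ if $u$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}, assuming Lemma~\ref{lem:1}]
We have $\langle f,Pf\rangle=\E f(g)f(g+r)$, where $(m,n)$ is distributed according to $\mu$. The event $r=0$ is negligible. For $r\ne0$ the average over $z$ is at most $2$ by Lemma~\ref{lem:2}, so the elements $g\notin I$ contribute $o(1)$. Hence
\begin{equation}
\label{eq:2.14}
\E\,1_{r\ne0}\,1_I(g)f(g)f(g+r)\ge\delta^2/3 .
\end{equation}
It follows that the pairs $(m,n)$ with $r\ne0$ and $\E_{g,z}1_I(g)f(g)f(g+r)\ge\delta^2/6$ have measure at least $\delta^2/12$. By (a) there are $\gg M^2$ of them.

For each such pair there is a $g\in I$ for which
\[
q=Wd(g)z+h\qquad\text{and}\qquad p=Wd(g+r)z+h
\]
both lie in $\mathcal A$ for $\gg N(\log x)^{-2}$ values of $z$. These primes are distinct and at most $x$, and they satisfy \eqref{eq:2.1} by \eqref{eq:2.9}. Since $w=(\log x)^{1/3}$, the number of solutions exceeds $x\exp(-\sqrt{\log x})$.
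\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}, assuming Lemma~\ref{lem:1}]
For a pair $\sigma=(m,n)$ in the support of $\mu$ write $r_\sigma=r(m,n)$ and
\[
\rho_\sigma=\frac{m^2-n^2}{2mn},\qquad s_\sigma=\frac{m^2+n^2}{2mn},\qquad\text{so that}\quad1+\rho_\sigma^2=s_\sigma^2 .
\]
For $g\in I$ the number $d(g)s_\sigma$ is an integer not exceeding $\exp(2y^3)$. Put $\Theta(g,\sigma)=\nu(d(g)s_\sigma)-1$ if $g\in I$, and $\Theta(g,\sigma)=0$ otherwise. We claim that
\begin{equation}
\label{eq:2.15}
U:=\E\,f(g)f(g+r_\sigma)\Theta(g,\sigma)=O(\xi^{1/8}).
\end{equation}

Let $\sigma,\tau$ be independent with distribution $\mu$. Cauchy's inequality in $(g,z)$ gives
\[
U^2\le\E\,\nu(g)\Theta(g,\sigma)\Theta(g,\tau)f(g+r_\sigma)f(g+r_\tau).
\]
Substitute $g=g'-r_\sigma-r_\tau$. The last two factors become $f(g'-r_\tau)$ and $f(g'-r_\sigma)$. We apply \eqref{eq:2.12}, with $g'$ in the role of $g$, to
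\[
A_1=\nu(g'-r_\sigma),\qquad A_2=\nu(g'-r_\tau),\qquad H=\nu(g)\Theta(g,\sigma)\Theta(g,\tau).
\]
The first two averages on the right of \eqref{eq:2.12} are again at most $2$.

In the last average we need only consider the case in which all four values of $g$ lie in $I$, a condition independent of $z$. By \eqref{eq:2.9} we then have a product of sixteen factors $\nu$ or $\nu-1$. Their arguments are $d(g')$ times the numbers
\[
\frac1{\rho_\alpha},\quad\frac1{\rho_\beta},\quad\frac1{\rho_\alpha\rho_\beta},\quad\frac{s_\alpha}{\rho_\alpha\rho_\beta},\quad\frac{s_\beta}{\rho_\alpha\rho_\beta}
\qquad\bigl(\alpha\in\{\sigma,\sigma'\},\ \beta\in\{\tau,\tau'\}\bigr).
\]
The quotient of any two of these depends on at least one of the four variables through a factor $\rho^{\pm1}$, $s^{\pm1}$ or $(s/\rho)^{\pm1}$. Each such factor is a non-constant rational function of $m/n$. By \eqref{eq:2.8} the sixteen arguments are therefore distinct outside a negligible event, and the last average is $O(\xi)$ by Lemma~\ref{lem:2}. This proves \eqref{eq:2.15}.

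For large $u$, \eqref{eq:2.14} and \eqref{eq:2.15} give
\[
\E\,1_I(g)f(g)f(g+r_\sigma)\nu(d(g)s_\sigma)\ge\delta^2/4 .
\]
So for some $g\in I$ and some $\sigma$ the product is nonzero for $\gg N(\log x)^{-3}$ values of $z$. Each gives a solution of \eqref{eq:1.1} with $p,q$ as before and $v=Wd(g)s_\sigma z$. Since $P^-(v+h)\ge N^{1/u}$ and $v+h\le x=N^{1+o(1)}$, the number $v+h$ has at most $u$ prime factors.
\end{proof}

\section{Proof of Lemma~\ref{lem:1}. Completion of the proof of Theorems~\ref{th:1} and~\ref{th:2}}
\label{sec:3}

We keep \eqref{eq:2.2} and \eqref{eq:2.3}, but none of the later parameters of Section~\ref{sec:2}. In particular $x$ and $y$ are now real variables.

Two devices are taken from \cite{FKM2025}. One linear form is made divisible by a number $Q$ which is averaged over a multiplicative F{\o}lner set, and a real weight takes care of the characters $n^{it}$. In \cite{FKM2025} the limit $M\to\infty$ is taken for a fixed character. We need a bound which is uniform in the character, and we need the values of the forms to be smooth. Both will come from a compactness argument.

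Near $(t_0,1)$ the map $(x,y)\mapsto(\log\rho(x/y),y)$ is a diffeomorphism. So there is a continuous probability density $\psi(x,y)$, supported in a compact set on which all $L_i$ are positive, under which $\log\rho(x/y)$ has a symmetric triangular distribution about $0$. This distribution has a non-negative Fourier transform, that is,
\begin{equation}
\label{eq:3.1}
\iint\psi(x,y)\,\rho(x/y)^{it}\,dx\,dy\ge0\qquad(t\in\mathbb R).
\end{equation}
For $j\ge2$ let
\[
\mathcal Q_j=\Bigl\{\prod_{\ell\le j}\ell^{e_\ell}:\ j<e_\ell\le2j\Bigr\}.
\]
For any function $F$ we write $F^{(i)}=F$ if $i\le k$ and $F^{(i)}=\overline F$ if $i>k$.

Given $M$ and a character $\chi$, let $F(n)=\chi(n)$ if $n$ has no prime factor exceeding $M^\eta$, and $F(n)=0$ otherwise. This function is completely multiplicative. Put
\begin{equation}
\label{eq:3.2}
S_j(M,\chi)=\chi(\kappa)\,\E_{Q\in\mathcal Q_j}\frac Q{M^2}\sum_{\substack{m,n\\Q\mid n}}\psi\Bigl(\frac mM,\frac nM\Bigr)\prod_{i=1}^{2k}F^{(i)}(L_i(m,n)).
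\end{equation}
Thus $S_j(M,\chi)=\sum_{m,n}\mu_j(m,n)\chi(\rho(m/n))$, where the weights $\mu_j\ge0$ do not depend on $\chi$ and satisfy (a) with a constant depending on $j$. The measure $\mu$ will be a normalized convex combination of the $\mu_j$.

Our main tool is the structure theorem of Frantzikinakis and Host \cite[Theorem~2.1]{FH2017}, which we state on an interval. Here $U^s[X]$ is the normalized Gowers norm on $\{1,\dots,X\}$.

\smallskip
\noindent
{\bf Proposition C}.
{\it For $s\ge2$ and $\varepsilon_1>0$ there are positive integers $Q_0,R,X_0$ with the following property. For every $X\ge X_0$ and every multiplicative function $F$ with $|F|\le1$ we can write $F=F_{\rm st}+F_{\rm un}$ on $\{1,\dots,X\}$, where
\[
|F_{\rm st}|\le1,\qquad\|F_{\rm un}\|_{U^s[X]}\le\varepsilon_1,
\]
and $|F_{\rm st}(n+Q_0)-F_{\rm st}(n)|\le R/X$ for $1\le n\le X-Q_0$.}

\smallskip
Let $\Zh$ be the ring of profinite integers, with its Haar probability measure.

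\begin{lemma}
\label{lem:5}
Every sequence of pairs $(M,\chi_M)$ with $M\to\infty$ has a subsequence for which the following holds. There are a character $\chi$ and a measurable function $\Phi$ on $\Zh\times(0,\infty)$ with $|\Phi|\le1$ such that
\begin{equation}
\label{eq:3.3}
\Phi(\ell a,\ell x)=\chi(\ell)\Phi(a,x)\quad\text{almost everywhere, for every prime }\ell,
\end{equation}
and, for every $j$, the numbers $S_j(M,\chi_M)$ tend to
\begin{equation}
\label{eq:3.4}
I_j(\Phi)=\chi(\kappa)\,\E_{Q\in\mathcal Q_j}\int\psi(x,y)\prod_{i=1}^{2k}\Phi^{(i)}\bigl(L_i(a,Qb),L_i(x,y)\bigr)\,da\,db\,dx\,dy .
\end{equation}
Here $a$ and $b$ run over $\Zh$, and $\Phi(a,x)\,da\,dx$ is the vague limit of the measures $M^{-1}\sum_nF(n)\delta_{(n,n/M)}$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\chi_M$ tends pointwise to a character $\chi$ and the measures converge vaguely. With $1$ in place of $F$ the measures tend to $da\,dx$. So the limit has a density $\Phi$ with $|\Phi|\le1$. For fixed $\ell$ and large $M$ we have $F(\ell n)=\chi_M(\ell)F(n)$. The map $(a,x)\mapsto(\ell a,\ell x)$ is a measure preserving bijection onto $\ell\Zh\times(0,\infty)$, and \eqref{eq:3.3} follows.

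Fix $j$. For a positive integer $D$ put
\[
F_D(n)=\E_{1\le e\le M/D^2}F(n+De),
\]
and let $S_{j,D}$ be the sum \eqref{eq:3.2} with $F_D$ in place of $F$. We first show that
\begin{equation}
\label{eq:3.5}
\limsup_{M\to\infty}|S_j-S_{j,D}|\to0\qquad\text{as $D\to\infty$ through the factorials.}
\end{equation}
Apply Proposition~C with $s=2k$ and with $X\asymp M$ so large that $L_i(m,n)+M\le X$ throughout \eqref{eq:3.2}. Extend $F_{\rm un}$ by zero. If $Q_0\mid D$, then for all arguments occurring in \eqref{eq:3.2}
\[
F(n)-F_D(n)=F_{\rm un}(n)-\E_eF_{\rm un}(n+De)+O(R/D).
\]
Replace the factors $F$ by $F_D$ one at a time. Apart from $O(R/D)$, we are left with averages of sums of the shape \eqref{eq:3.2} in which one function is a translate of $F_{\rm un}$ and the others are bounded. All these functions may be taken to vanish outside $[-X,X]$.

On the resulting range of $(m,n)$, the weight $1_{Q\mid n}\psi(m/M,n/M)$ can be uniformly approximated by linear combinations of exponentials $e^{i(\alpha m+\beta n)}$, with coefficients independent of $M$. Each exponential is a product of linear phases in $L_1$ and $L_{2k}$, and linear phases do not change the $U^{2k}$ norm. As the forms are pairwise non-proportional, the generalized von Neumann theorem \cite[Proposition~7.1]{GT2010} shows that our sums tend to $0$ with $\varepsilon_1$, uniformly in $F$, in $D$ and in large $M$. This proves \eqref{eq:3.5}.

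Let $\Phi_D(a,x)$ be the mean of $\Phi$ over $(a+D\Zh)\times[x,x+1/D]$. For fixed $D$, vague convergence gives $F_D(n)=\Phi_D(n,n/M)+o(1)$. This holds uniformly for $n/M$ in compact subsets of $(0,\infty)$, since on each residue class modulo $D$ both sides are Lipschitz functions of $n/M$ with constant $O(D)$. So $S_{j,D}$ is asymptotically a Riemann sum, and $S_{j,D}\to I_j(\Phi_D)$.

Finally, $\Phi_D\to\Phi$ locally in $L^1$ as $D\to\infty$ through the factorials. Each argument of $\Phi$ in \eqref{eq:3.4} is distributed with a bounded density of compact support. Hence $I_j(\Phi_D)\to I_j(\Phi)$, and the lemma follows from \eqref{eq:3.5}.
\end{proof}

The next lemma is a known ergodicity property of the action of the rationals on the adeles (see \cite{BC1995}). We include a short proof.

\begin{lemma}
\label{lem:6}
If a bounded measurable function $\Phi$ satisfies \eqref{eq:3.3} with $\chi=1$, then it is constant almost everywhere.
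\end{lemma}

\begin{proof}
It is enough to treat the convolutions of $\Phi$, in the variable $s=\log x$, with smooth functions of compact support. So we may assume that $\Phi(a,e^s)$ is Lipschitz in $s$, uniformly in $a$, and that \eqref{eq:3.3} holds for every $x$ and almost all $a$.

Fix $D$. For a residue class $b$ modulo $D$ let $m_b(s)$ be the mean of $\Phi(\cdot,e^s)$ over $b+D\Zh$. For $\ell\nmid D$, the mean over $(b+D\Zh)\cap\ell\Zh$ is $m_{b/\ell}(s-\log\ell)$ by \eqref{eq:3.3}. The functions $(\ell\,1_{\ell\Zh}-1)/\sqrt{\ell-1}$ with $\ell\nmid D$ are orthonormal for the normalized measure on $b+D\Zh$. So Bessel's inequality gives
\begin{equation}
\label{eq:3.6}
\sum_{\ell\nmid D}\frac{|m_{b/\ell}(s-\log\ell)-m_b(s)|^2}\ell<\infty .
\end{equation}
Hence the average of $m_b(s-\log\ell)$ over the primes $\ell\le e^T$, $\ell\equiv1\pmod D$, with weights $1/\ell$, tends to $m_b(s)$ as $T\to\infty$. By the prime number theorem in progressions and the uniform continuity of $m_b$, this average equals
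\[
\frac1{\log T}\int_1^Tm_b(s-v)\,\frac{dv}v+o(1).
\]
A fixed change of $s$ alters the integral by $O(1)$. Therefore $m_b$ does not depend on $s$.

Now \eqref{eq:3.6} and Dirichlet's theorem show that all reduced classes modulo $D$ have the same mean $\beta_D$. A class $b$ with $(b,D)=e$ is $e$ times a reduced class modulo $D/e$, so by \eqref{eq:3.3} it has mean $\beta_{D/e}$. Summing over all classes gives $D\beta_1=\sum_{e\mid D}\varphi(e)\beta_e$, and by induction $\beta_D=\beta_1$ for every $D$. Thus $\Phi(\cdot,e^s)$ has mean $\beta_1$ on every residue class, for every $s$.
\end{proof}

\begin{lemma}
\label{lem:7}
If $|\Phi|\le1$ and \eqref{eq:3.3} holds, then $\liminf_{j\to\infty}\Re I_j(\Phi)\ge0$.
\end{lemma}

\begin{proof}
Suppose first that $\chi(n)=n^{it}$ for some real $t$. Lemma~\ref{lem:6}, applied to $\Phi(a,x)x^{-it}$, shows that $\Phi(a,x)=\beta x^{it}$ for a constant $\beta$. Exactly $k$ of the factors in \eqref{eq:3.4} are conjugated, so by \eqref{eq:3.1}
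\begin{equation}
\label{eq:3.7}
I_j(\Phi)=|\beta|^{2k}\iint\psi(x,y)\rho(x/y)^{it}\,dx\,dy\ge0 .
\end{equation}

Suppose now that $\chi$ is not of this form. We show that $I_j(\Phi)\to0$. For $i<2k$ we have $L_i(a,Qb)=a_ia+b_iQb$ with $a_i\ne0$, and the point $(a_ia,L_i(x,y))$ is distributed with a bounded density of compact support. As $j\to\infty$ the elements $Qb$ tend to $0$ in $\Zh$, uniformly for $Q\in\mathcal Q_j$ and $b\in\Zh$. Since translation is continuous in $L^1$, we may delete the terms $b_iQb$ for $i<2k$ at a cost of $o(1)$. Thus
\begin{equation}
\label{eq:3.8}
I_j(\Phi)=\chi(\kappa)\iint\psi(x,y)A(x,y)\overline{\Psi_j(y)}\,dx\,dy+o(1),
\end{equation}
where
\[
A(x,y)=\int\prod_{i<2k}\Phi^{(i)}\bigl(a_ia,L_i(x,y)\bigr)\,da,\qquad\Psi_j(y)=\E_{Q\in\mathcal Q_j}\int\Phi(Qb,y)\,db .
\]
The function $A$ is bounded and does not depend on $j$.

For $\ell\le j$ the sets $\mathcal Q_j$ and $\ell\mathcal Q_j$ have a proportion $1-1/j$ of their elements in common. So \eqref{eq:3.3} gives
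\[
|\Psi_j(\ell y)-\chi(\ell)\Psi_j(y)|\le2/j\qquad\text{for almost all }y.
\]
Any weak-$*$ limit point $\Psi$ of the $\Psi_j$ in $L^\infty(0,\infty)$ therefore satisfies $\Psi(\alpha y)=\chi(\alpha)\Psi(y)$ almost everywhere, for each $\alpha\in\Q_{>0}$. If $\Psi\ne0$, a multiplicative convolution produces a nonzero continuous solution of this equation. Then $\chi$ is continuous for the real topology, so $\chi(n)=n^{it}$ for some $t$, contrary to our assumption. Hence $\Psi_j\to0$ in the weak-$*$ topology, and $I_j(\Phi)\to0$ by \eqref{eq:3.8}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:1}]
By Dickman's theorem, the proportion of integers in $[M,2M]$ with no prime factor exceeding $M^\eta$ tends to a limit $\beta_0>0$. If $\chi_M=1$ in Lemma~\ref{lem:5}, then $\Phi$ is constant by Lemma~\ref{lem:6}, and the constant must be $\beta_0$. So \eqref{eq:3.7} gives
\begin{equation}
\label{eq:3.9}
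\lim_{M\to\infty}S_j(M,1)=\beta_0^{2k}\qquad\text{for every }j.
\end{equation}

Let $\mathcal K$ be the set of all sequences $\zeta=(\zeta_j)_{j\ge2}$ which are coordinatewise limits of $(S_j(M,\chi_M))_{j\ge2}$ along some sequence of pairs with $M\to\infty$. By a diagonal argument $\mathcal K$ is a closed subset of a countable product of closed unit discs, so it is compact. The functions
\[
h_j(\zeta)=\max(0,-\Re\zeta_j)
\]
are continuous on $\mathcal K$ and bounded by $1$. By Lemmas~\ref{lem:5} and~\ref{lem:7} they tend to $0$ pointwise.

By the Riesz representation theorem and dominated convergence, $h_j\to0$ weakly in $C(\mathcal K)$. Mazur's theorem now provides a finite convex combination with $\sum_j\lambda_jh_j\le\varepsilon\beta_0^{2k}/2$ everywhere on $\mathcal K$. Every sequence of pairs $(M,\chi_M)$ with $M\to\infty$ has a subsequence giving a point of $\mathcal K$, so
\begin{equation}
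\label{eq:3.10}
\liminf_{M\to\infty}\ \inf_\chi\ \Re\sum_j\lambda_jS_j(M,\chi)\ge-\frac\varepsilon2\,\beta_0^{2k}.
\end{equation}

Let $\mu$ be $\sum_j\lambda_j\mu_j$ divided by its total mass, which tends to $\beta_0^{2k}$ by \eqref{eq:3.9}. The coefficients $\lambda_j$ do not depend on $M$, so (a) holds. Property (b) follows from \eqref{eq:3.10} for large $M$. This establishes Lemma~\ref{lem:1}, and the proofs of Theorems~\ref{th:1} and~\ref{th:2} are complete.
\end{proof}

\end{document}
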